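# Homogenization of nonconvex Hamilton–Jacobi equations in independent random media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove almost sure homogenization of coercive Hamilton–Jacobi equations in every dimension, with no assumption on the shape of the Hamiltonian in the gradient variable. The Hamiltonian may be any continuous function of i.i.d. variables whose law has compact connected support. The result also holds for viscous equations under the usual superlinear growth conditions. For first-order equations we further treat Poisson obstacles of every intensity, and monotone Bernoulli media for all but countably many parameters.

## 1. Introduction

Fix $d\ge1$ and $\sigma\ge0$. We study the limit $\varepsilon\to0$ in

$$u^\varepsilon_t-\varepsilon\sigma\Delta u^\varepsilon+H(Du^\varepsilon,x/\varepsilon,\omega)=0\quad\text{in }\mathbb R^d\times(0,\infty),\qquad u^\varepsilon(\cdot,0)=g. \tag{1.1}$$

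### 1.1 Previous results

In stationary ergodic media, homogenization holds for convex $H$ [S, RT, LS, KRV]. For $\sigma=0$, Armstrong and Souganidis [AS] extended this to level-set convex $H$. In dimension one no convexity is needed [ATY2, G1, KY, D2, J].

For $d\ge2$, Ziliotto [Z] showed that homogenization can fail. Feldman and Souganidis [FS] showed that it can fail for $H_0(p)+V(x,\omega)$ whenever $H_0$ has a strict saddle point. Viscous counterexamples are given in [FFZ] and, even for level-set convex $H$, in the recent paper of Jin [J]. These examples use long-range correlations. They leave open whether independence restores homogenization for general coercive $H$.

The positive nonconvex results in $d\ge2$ require special structure:

- particular min–max forms [ATY1, QTY, G2], or compatible convex branches [J];
- a rotationally invariant law [CS];
- finite range of dependence together with positive homogeneity in $p$ (Armstrong–Cardaliaguet [AC]), strictly star-shaped sublevel sets [FS], or an orientation condition that excludes coercivity (Davini–Saona–Ziliotto [DSZ]).

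To my knowledge, the question was open for general coercive $H_0$ even in the model

$$H(p,x,\omega)=H_0(p)+\sum_{z\in\mathbb Z^d}\omega_z\,\varphi(x-z),\qquad \omega_z\text{ i.i.d. uniform on }[0,1], \tag{1.2}$$

with $\varphi$ Lipschitz and compactly supported.

### 1.2 New results

A family of continuous functions $H(p,x)$ is *admissible* if the following hold uniformly over the family.

**(A1)** For each $R$, the function $H$ is bounded, uniformly continuous, and Lipschitz in $p$ on $B_R\times\mathbb R^d$.

**(A2)** $\inf_xH(p,x)\to\infty$ as $|p|\to\infty$.

**(A3)** If $\sigma>0$, then $H$ is locally Lipschitz and, for some $\gamma>1$ and $C_0>0$,

$$H\ge C_0^{-1}|p|^\gamma-C_0,\qquad |H|+|D_xH|+(1+|p|)|D_pH|\le C_0(1+|p|^\gamma).$$

A *random Hamiltonian* is a random element of an admissible family. For $L\ge1$, let $v_L(\cdot,p)$ be the bounded Lipschitz viscosity solution of

$$L^{-1}v_L-\sigma\Delta v_L+H(p+Dv_L,x)=0\quad\text{in }\mathbb R^d, \tag{1.3}$$

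and put $F_L(x,p)=-v_L(x,p)/L$. We say that $H$ *homogenizes* if there is a deterministic $\overline H$ such that, almost surely,

$$F_L(Lx,p)\to\overline H(p)\quad\text{as }L\to\infty,\text{ locally uniformly in }(x,p). \tag{1.4}$$

In that case $\overline H$ is locally Lipschitz and coercive. Moreover, almost surely and for every bounded uniformly continuous $g$, the solutions of (1.1) converge locally uniformly to the solution of $u_t+\overline H(Du)=0$, $u(\cdot,0)=g$. This standard implication is recalled in Section 2.

On a product space $\Omega=E^{\mathbb Z^d}$, write $(\tau_z\omega)_y=\omega_{y+z}$. We call $H$ *stationary* if $H(p,x+z,\omega)=H(p,x,\tau_z\omega)$ for all $z\in\mathbb Z^d$.

**Theorem 1.** *Let $d\ge1$ and $\sigma\ge0$. Let $E$ be a compact connected metric space, and let $\nu$ be a probability measure on $E$ with full support. Equip $\Omega=E^{\mathbb Z^d}$ with the product topology and the measure $\nu^{\otimes\mathbb Z^d}$. Then every stationary random Hamiltonian that is continuous on $\mathbb R^d\times\mathbb R^d\times\Omega$ homogenizes.*

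For $\sigma=0$, this covers (1.2) with any locally Lipschitz coercive $H_0$ and any law of $\omega_0$ whose support is a compact interval. The theorem requires neither a density, nor monotonicity in $\omega$, nor a separated form of $H$.

**Theorem 2.** *Let $d\ge1$ and $\sigma=0$.*

*(a) Let $\Pi$ be a Poisson process on $\mathbb R^d$ of any constant positive intensity. Let $\varphi\ge0$ be continuous and vanish at infinity, and set $V(x)=\sup_{y\in\Pi}\varphi(x-y)$. Let $H_0(p,v)$ be continuous on $\mathbb R^d\times[0,\max\varphi]$, and locally Lipschitz and coercive in $p$, uniformly in $v$. Suppose $H_0$ is nondecreasing in $v$, or nonincreasing in $v$. Then $H_0(p,V(x))$ homogenizes.*

*(b) Let $H$ be admissible, stationary and continuous on $\mathbb R^d\times\mathbb R^d\times\{0,1\}^{\mathbb Z^d}$, and nondecreasing in $\omega$. Then $H$ homogenizes under the Bernoulli$(\theta)$ product measure for all but countably many $\theta\in[0,1]$.*

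Both theorems rest on a criterion that applies to arbitrary finite-range media. *Finite range of dependence* means that the restrictions of $H$ to $\mathbb R^d\times U$ and $\mathbb R^d\times U'$ are independent whenever $\operatorname{dist}(U,U')$ exceeds a fixed constant. Write $m_L(p)=\mathbb E F_L(0,p)$.

**Theorem 3.** *Let $H$ be a random Hamiltonian with $\mathbb Z^d$-invariant law and finite range of dependence. Suppose that, for every $p$ and every $t>0$,*

$$\mathbb P\big(|F_L(0,p)-m_L(p)|>t\big)=O\big((\log L)^{-40d}\big)\quad\text{as }L\to\infty. \tag{1.5}$$

*Then $H$ homogenizes.*

I do not prove (1.5) for every finite-range law. That more general question, and the removal of the countable set in Theorem 2(b), remain open.

### 1.3 Method

As in [AS], we work one level $\mu$ at a time, comparing (1.3) with approximate supercorrectors and approximate subcorrectors separately. In [AS] these come from the metric problem and the subadditive ergodic theorem. Here we obtain them from (1.3) at a smaller scale.

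The obstacle is that, without convexity, a single small defect can change the large-scale level by an amount of order one. The main new step, Lemma 3.1, says that a defect is harmless at level $\mu$ for a whole ball of slopes if *one* slope in the ball still has a supercorrector across it. Iterating this shows that the range of $m_L$ on a ball cannot drift unless it collapses to a point. This forces $m_L$ to converge.

The comparison argument is a version of Evans's perturbed test function method [E]. Allowing one bad region per scale is borrowed from multiscale analysis of Anderson localization [vDK]. For concentration we use Talagrand's $L^1$–$L^2$ method [T] in its semigroup form [CL], with the averaging device of Benjamini, Kalai and Schramm [BKS]. Matic and Nolen [MN] used Talagrand's method for convex Hamilton–Jacobi equations.

## 2. Deterministic preliminaries

Fix $R\ge1$ and consider slopes $p\in B_R$. Constants $C$ depend on $d,\sigma,R$ and the admissible family.

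Equation (1.3) has a bounded Lipschitz solution, with

$$\inf_xH(p,x)\le F_L(\cdot,p)\le\sup_xH(p,x),\qquad |v_L|\le CL,\qquad |Dv_L|\le C. \tag{2.1}$$

For $\sigma=0$ this follows from Perron's method and coercivity [CIL].

For $\sigma>0$ it is the usual Bernstein estimate, which does not use convexity (see also [AT]). If $H$ is smooth and periodic, differentiating (1.3) gives, at a maximum of $|Dv_L|^2$,

$$(H+v_L/L)^2\le d\sigma|D_xH|\,|Dv_L|.$$

Since $2\gamma>\gamma+1$, this bounds the gradient, and the continuity method gives existence. General $H$ are handled by locally uniform approximation. Elliptic regularity gives $v_L\in C^2$.

The function $u(x)=p\cdot x+v_L(x,p)$ solves

$$-\sigma\Delta u+H(Du,x)=F_L(x,p). \tag{2.2}$$

Thus $v_L$ is a supercorrector at level $\mu$ wherever $F_L\ge\mu$.

We use the following standard fact. Suppose $u,w$ are $K$-Lipschitz, $f_1,f_2$ are continuous, and

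$$-\sigma\Delta u+H(Du,x)\le f_1,\qquad -\sigma\Delta w+H(Dw,x)\ge f_2.$$

Let $\Lambda$ be a Lipschitz constant of $H$ in $p\in\overline B_K$. Then, in the viscosity sense,

$$-\sigma\Delta(u-w)-\Lambda|D(u-w)|\le f_1-f_2. \tag{2.3}$$

For $\sigma=0$ this follows by doubling variables. For $\sigma>0$ we only use it when one of the functions is $C^2$, in which case it is immediate.

**Lemma 2.1 (local comparison).** *Let $L,N\ge1$. Let $v$ be a subsolution and $w$ a supersolution of (1.3) in $B(x_0,LN)$. Suppose both are $K$-Lipschitz and bounded in absolute value by $KL$. Then $v(x_0)-w(x_0)\le C_KL/N$.*

*Proof.* By (2.3), $Z=v-w$ satisfies $Z/L-\sigma\Delta Z-\Lambda|DZ|\le0$. The smooth function

$$b(x)=\frac{2K}{N}\Big(\sqrt{L^2+|x-x_0|^2}+(\Lambda+d\sigma)L\Big)$$

is a strict supersolution of this inequality, and $b\ge2KL\ge Z$ on the boundary. Hence $Z-b$ has no positive maximum. ∎

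Letting $N\to\infty$ gives comparison and uniqueness for bounded Lipschitz solutions. Inserting $v_L$ plus a constant into the equation with a different $p$ or $L$, and using (2.1), gives

$$|F_L(x,p)-F_{L'}(x',p')|\le C\Big(\frac{|x-x'|}{L}+|p-p'|+\Big|\log\frac{L'}L\Big|\Big). \tag{2.4}$$

In the same way, there is a $K$, depending on $R$ and the family containing $H$, such that for any admissible $\widetilde H$,

$$|F_L-\widetilde F_L|\le\sup_{B_K\times\mathbb R^d}|H-\widetilde H|\qquad\text{on }\mathbb R^d\times B_R. \tag{2.5}$$

**Lemma 2.2.** *Let $M\ge L\ge1$ and $N\ge1$.*

*(a) There is a quantity $F_L^N(y,p)$, depending only on the restriction of $H$ to $\mathbb R^d\times\overline B(y,LN)$, with $|F_L^N(y,p)-F_L(y,p)|\le C/N$.*

*(b) We have*

$$\inf_{|y|\le MN}F_L(y,p)-\frac CN\le F_M(0,p)\le\sup_{|y|\le MN}F_L(y,p)+\frac CN.$$

*Proof.* (a) Compose $H$, in the variable $x$, with the nearest-point projection onto $\overline B(y,LN)$. This preserves (A1)–(A3). Let $F_L^N(y,p)$ be the value of $F_L(y,p)$ for the new Hamiltonian, and apply Lemma 2.1.

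(b) Let $c$ be the infimum and put $w=v_L-c(M-L)$. In $B(0,MN)$,

$$w/M-\sigma\Delta w+H(p+Dw,x)=(1-L/M)(F_L-c)\ge0.$$

Lemma 2.1 gives $v_M(0,p)\le w(0)+CM/N\le-cM+CM/N$. The other bound is symmetric. ∎

**Lemma 2.3 (approximation).** *Suppose that, for every $K$ and $\eta>0$, one can couple $H$ with a homogenizing random Hamiltonian $\widetilde H$ so that $|H-\widetilde H|\le\eta$ on $B_K\times\mathbb R^d$ almost surely. Then $H$ homogenizes.*

*Proof.* Take $K\to\infty$ and $\eta\to0$ along a sequence. By (2.5), the effective Hamiltonians of the approximations are uniformly Cauchy on each $B_R$, and (1.4) holds with their limit. ∎

**From (1.4) to the Cauchy problem.** Problem (1.1) is well posed and nonexpansive in the supremum norm of $g$. For smooth $g\in W^{2,\infty}$, its solutions are Lipschitz uniformly in $\varepsilon\le1$. For $\sigma>0$, see [D1] and [DK, Theorem 2.8]. It therefore suffices to identify a subsequential limit $u$ for such $g$.

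For any $p$, the function $w^\varepsilon(x)=p\cdot x+\varepsilon v_{1/\varepsilon}(x/\varepsilon,p)$ converges locally uniformly to $p\cdot x-\overline H(p)$. It solves

$$-\varepsilon\sigma\Delta w^\varepsilon+H(Dw^\varepsilon,x/\varepsilon)=F_{1/\varepsilon}(x/\varepsilon,p).$$

Apply the time-dependent form of (2.3) to $\pm(u^\varepsilon-w^\varepsilon)$ and pass to the limit. This gives, in the viscosity sense,

$$-\Lambda|Du-p|\le u_t+\overline H(p)\le\Lambda|Du-p|.$$

Choosing $p$ to be the gradient of the test function at the contact point yields $u_t+\overline H(Du)=0$.

## 3. Repairing a defect at a fixed level

**Lemma 3.1.** *There are constants $C,N_*$ with the following property. Let $I\subset B_R$ be a closed ball. Let $q\in I$, $\mu\in\mathbb R$, $z\in\mathbb R^d$, $L\ge1$ and $N\ge N_*$. Suppose that for every $y\in B(0,LN^5)$:*

*(i) $F_L(y,q)\ge\mu$;*

*(ii) if $|y-z|>LN^2$, then $F_L(y,p')\ge\mu$ for all $p'\in I$.*

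*Then*

$$F_{LN^3}(0,p)\ge\mu-C/N\qquad\text{for all }p\in I.$$

*If instead $F_L\le\mu$ in (i) and (ii), then $F_{LN^3}(0,p)\le\mu+C/N$ for all $p\in I$.*

*Proof.* Fix $p\in I$, and set $r=LN^2$ and $M=LN^3$.

*Step 1: bend the plane of slope $p$ so that it has slope $q$ near $z$.* Fix a smooth function $\beta:\mathbb R\to\mathbb R$ such that $\beta(t)=t$ for $|t|\le4R$, $0\le\beta'\le1$, and $\beta'$ has compact support. Fix a smooth, compactly supported $\chi:\mathbb R^d\to[0,1]$ equal to $1$ on $B_1$. Define

$$\psi(x)=r\,\beta\Big(\frac{(q-p)\cdot(x-z)}r\Big)\chi\Big(\frac{x-z}{rN}\Big),$$

$$P(x)=p+\beta'\Big(\frac{(q-p)\cdot(x-z)}r\Big)\chi\Big(\frac{x-z}{rN}\Big)(q-p).$$

Then $P(x)$ lies on the segment $[p,q]\subset I$. For $N\ge2$ we have $P=q$ on $B(z,2r)$. Direct differentiation gives

$$|\psi|\le Cr,\qquad|p+D\psi-P|\le C/N,\qquad|D^2\psi|\le C/r.$$

*Step 2: touch the large-scale solution from above.* Let

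$$h(x)=N^{-1}\big(\sqrt{M^2+|x|^2}-M\big).$$

Then $|Dh|\le1/N$ and $|D^2h|\le C/r$. Since $v_M$ is bounded, $v_M(\cdot,p)-\psi-h$ has a global maximum at some point $x_0$. Comparison with its value at $0$ gives

$$v_M(x_0,p)-h(x_0)\ge v_M(0,p)-Cr.$$

As $|v_M|\le CM$, $h\ge0$ and $r/M=1/N$, it follows that

$$|x_0|\le CMN,\qquad F_M(0,p)\ge F_M(x_0,p)-C/N. \tag{3.1}$$

Put $p'=P(x_0)$ and $u(x)=p\cdot x+v_M(x,p)$. Use maximality at $x_0$, Taylor's formula for $\psi+h$, and the inequality $|x-x_0|/N\le L+|x-x_0|^2/r$. They give, for all $x$,

$$u(x)-u(x_0)\le p'\cdot(x-x_0)+C_1L+C_1|x-x_0|^2/r. \tag{3.2}$$

*Step 3: compare with the small-scale solution of slope $p'$.* Let $w(x)=p'\cdot x+v_L(x,p')$ and

$$\Phi(x)=u(x)-w(x)-(C_1+1)|x-x_0|^2/r.$$

By (3.2) and $|v_L|\le CL$,

$$\Phi(x)-\Phi(x_0)\le CL-|x-x_0|^2/r.$$

So $\Phi$ has a global maximum at a point $y$ with $|y-x_0|\le C\sqrt{Lr}=CLN$.

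At $y$, the gradient and the Laplacian of the quadratic term are bounded by $C/N$. Hence (2.2) and (2.3) give

$$F_M(y,p)\ge F_L(y,p')-C/N. \tag{3.3}$$

If $N_*$ is large, then $|y|<LN^5$ and $|y-x_0|<r$. There are two cases.

- If $|y-z|>r$, then $F_L(y,p')\ge\mu$ by (ii).
- If $|y-z|\le r$, then $x_0\in B(z,2r)$. Thus $p'=q$, and $F_L(y,p')\ge\mu$ by (i).

Finally, $|F_M(y,p)-F_M(x_0,p)|\le C/N$ by (2.4). Together with (3.1) and (3.3), this proves the first assertion.

For the second assertion, replace maxima by minima and change the signs of $h$ and of the quadratic term. ∎

## 4. Proof of Theorem 3

Fix a closed ball $I\subset B_R$, and define

$$a(L)=\min_Im_L,\qquad b(L)=\max_Im_L,\qquad \pi(L,\mu)=\mathbb P\Big(\min_{p\in I}F_L(0,p)<\mu\Big).$$

The functions $a$ and $b$ are continuous by (2.4). In this section $L$ is large and $N=N(L)=(\log L)^2$. Applying (1.5) on a finite net in $I$ and using (2.4), we get

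$$\mathbb P\Big(\max_{p\in I}|F_L(0,p)-m_L(p)|>t\Big)\le C_tN^{-20d}. \tag{4.1}$$

### Step 1: a recursion at each level

We claim that there is a constant $C_2$ such that, for all large $L$, all $\mu$ and all $q\in I$,

$$\pi(LN^3,\mu-C_2/N)\le CN^{12d}\pi(L,\mu)^2+CN^{6d}\,\mathbb P\big(F_L(0,q)<\mu\big), \tag{4.2}$$

and

$$\pi(M,\mu-C_2/N)\le CN^{6d}\pi(L,\mu)\qquad\text{for }L\le M\le LN^3. \tag{4.3}$$

Consider the grid $\mathcal G=\lceil L/N\rceil\mathbb Z^d\cap B(0,2LN^5)$. It has at most $CN^{6d}$ points. Every point of $B(0,LN^5)$ is within $CL/N$ of $\mathcal G$, and moving by this distance changes $F_L$ by at most $C/N$. So (4.3) follows from Lemma 2.2(b), invariance of the law, and a union bound.

Let $C_3$ be the constant in Lemma 2.2(a). Call $y\in\mathcal G$ *bad* if

$$\min_{p\in I}F_L^N(y,p)<\mu-C_3/N.$$

Each point is bad with probability at most $\pi(L,\mu)$. For large $L$, these events are independent for two points more than $LN^2/2$ apart. Thus, outside an event whose probability is at most the right side of (4.2), both of the following hold:

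- any two bad points are within $LN^2/2$ of each other;
- $F_L(y,q)\ge\mu$ for every $y\in\mathcal G$.

Let $z$ be a bad point, or $z=0$ if there is none. If $y\in B(0,LN^5)$ and $|y-z|>LN^2$, then a grid point nearest to $y$ is not bad. The hypotheses of Lemma 3.1 therefore hold at level $\mu-C/N$. This proves (4.2).

### Step 2: persistence of a level

**Claim.** *For each $t>0$ there is $L_*$ such that, for all $L_*\le L\le L'$ and all $\lambda\in\mathbb R$,*

$$a(L)\ge\lambda\ \text{ and }\ b\ge\lambda\text{ on }[L,L']\quad\Longrightarrow\quad a(L')\ge\lambda-3t, \tag{4.4}$$

$$b(L)\le\lambda\ \text{ and }\ a\le\lambda\text{ on }[L,L']\quad\Longrightarrow\quad b(L')\le\lambda+3t. \tag{4.5}$$

To prove (4.4), define

$$L_0=L,\qquad N_k=(\log L_k)^2,\qquad L_{k+1}=L_kN_k^3,$$

$$\mu_0=\lambda-t,\qquad\mu_{k+1}=\mu_k-C_2/N_k.$$

For large $L_*$ we have $\log L_k\ge\log L+k$ and $N_{k+1}\le2N_k$. Increasing $L_*$, we ensure $\sum_kC_2/N_k\le t$. Hence $\lambda-2t\le\mu_k\le\lambda-t$ for all $k$.

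We show by induction that

$$\pi(L_k,\mu_k)\le N_k^{-13d}\qquad\text{whenever }L_k\le L'. \tag{4.6}$$

For $k=0$ this follows from $a(L)\ge\lambda$ and (4.1).

For the inductive step, use $b(L_k)\ge\lambda$ to choose $q_k\in I$ with $m_{L_k}(q_k)\ge\lambda$. By (4.1),

$$\mathbb P\big(F_{L_k}(0,q_k)<\mu_k\big)\le C_tN_k^{-20d}.$$

Then (4.2) gives, for large $L_*$,

$$\pi(L_{k+1},\mu_{k+1})\le C(1+C_t)N_k^{-14d}\le(2N_k)^{-13d}\le N_{k+1}^{-13d}.$$

This proves (4.6).

Now let $k$ be the last index with $L_k\le L'$. By (4.3) and (4.6),

$$\pi(L',\lambda-2t)\le CN_k^{-7d}<1/2.$$

The probability in (4.1) at scale $L'$ is also less than $1/2$. Evaluating at an outcome outside both events gives $a(L')\ge\lambda-3t$.

The proof of (4.5) is the same with all level inequalities reversed, using the second assertion of Lemma 3.1 in Step 1.

### Step 3: convergence of the means

Suppose that $L'\ge L_*$ and $b(L')-a(L')>8t$. Put

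$$\lambda_1=a(L')+4t,\qquad\lambda_2=b(L')-4t,$$

so that $\lambda_1<\lambda_2$. We claim that

$$a(S)<\lambda_1\quad\text{and}\quad b(S)>\lambda_2\qquad\text{for all }S\in[L_*,L']. \tag{4.7}$$

Otherwise, by continuity, there is a largest $S_0<L'$ at which (4.7) fails. On $[S_0,L']$ we then have $a\le\lambda_1<\lambda_2\le b$. If $a(S_0)\ge\lambda_1$, then (4.4) gives $a(L')\ge a(L')+t$. If $b(S_0)\le\lambda_2$, then (4.5) gives $b(L')\le b(L')-t$. Both are impossible, so (4.7) holds.

By (2.1) and (2.4), the family $(m_L)$ is precompact for locally uniform convergence on $\mathbb R^d$, and every limit is coercive. Let $A$ and $B$ be two subsequential limits as $L\to\infty$.

Suppose $A$ is not constant on $I$, and take $t$ small. In (4.7), first send $L'\to\infty$ along the sequence defining $A$. Then send $S\to\infty$ along the sequence defining $B$, and finally let $t\to0$. We obtain $\min_IB\le\min_IA$ and $\max_IB\ge\max_IA$. Thus, for every closed ball $I$,

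$$A\text{ is constant on }I,\quad\text{or}\quad A(I)\subset B(I). \tag{4.8}$$

The same statement holds with $A$ and $B$ exchanged.

If $A(p)\ne B(p)$, then $A(I)\cap B(I)=\varnothing$ for a small ball $I$ centered at $p$. By (4.8), both $A$ and $B$ are constant on that ball. Consequently, if $A(p_0)\ne B(p_0)$ for some $p_0$, the nonempty closed set

$$\{p:\ A(p)=A(p_0),\ B(p)=B(p_0)\}$$

is also open. It is then all of $\mathbb R^d$, which contradicts coercivity.

Hence $A=B$. So $m_L$ converges locally uniformly to a function $\overline H$.

### Step 4: almost sure convergence

Fix $x,p\in\mathbb Q^d$ and an integer $j\ge1$. Let $L_n=e^{n/j}$, and let $x_n$ be a lattice point nearest to $L_nx$. By invariance of the law and (1.5),

$$\sum_n\mathbb P\big(|F_{L_n}(x_n,p)-m_{L_n}(p)|>t\big)<\infty\qquad\text{for every }t>0.$$

By Borel–Cantelli, $F_{L_n}(x_n,p)\to\overline H(p)$ almost surely. Intersect these events over $x,p,j$. The estimate (2.4) then gives (1.4). ∎

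## 5. Concentration for Gaussian models

**Lemma 5.1.** *Equip $\mathbb R^n$ with the standard Gaussian measure. Let $g$ be Lipschitz, $A>0$ and $0<\rho<1$. Suppose*

$$\sum_i|\partial_ig|\le A\ \text{ a.e.},\qquad\mathbb E|\partial_ig|\le A\rho\ \text{ for every }i.$$

*Then, with $\ell=\log(1/\rho)$ and $m$ a median of $g$,*

$$\mathbb P(|g-m|\ge t)\le4\cdot2^{-t\sqrt\ell/(2A)}\qquad\text{for all }t>0.$$

*Proof.* Let $(P_s)$ be the Ornstein–Uhlenbeck semigroup. We use the variance identity and Nelson's hypercontractivity theorem [N]:

$$\operatorname{Var}\Phi=2\int_0^\infty e^{-2s}\sum_i\|P_s\partial_i\Phi\|_2^2\,ds,\qquad\|P_sf\|_2\le\|f\|_{1+e^{-2s}}.$$

Suppose that $|\partial_i\Phi|\le B$ and $\mathbb E|\partial_i\Phi|\le B\rho$ for all $i$. For $r=1+e^{-2s}$ we have $2/r-1=\tanh s$. Therefore

$$\|\partial_i\Phi\|_r^2\le B^2\big(\mathbb E|\partial_i\Phi|/B\big)^{2/r}\le B\,\mathbb E|\partial_i\Phi|\,e^{-\ell\tanh s}.$$

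Since $e^{-2s}\le(\tanh s)'$, integration gives

$$\operatorname{Var}\Phi\le\frac{2B}{\ell}\sum_i\mathbb E|\partial_i\Phi|. \tag{5.1}$$

Let $\delta=2A/\sqrt\ell$ and $c\ge m$. Apply (5.1) to $\Phi=\min\{1,(g-c)_+/\delta\}$, with $B=A/\delta$. The gradient of $\Phi$ vanishes a.e. outside $\{c<g<c+\delta\}$. Hence

$$\operatorname{Var}\Phi\le\frac{2A^2}{\ell\delta^2}\,\mathbb P(c<g<c+\delta)=\tfrac12\mathbb P(c<g<c+\delta).$$

On the other hand,

$$\operatorname{Var}\Phi\ge\mathbb P(\Phi=0)\,\mathbb P(\Phi=1)\ge\tfrac12\mathbb P(g\ge c+\delta).$$

It follows that $\mathbb P(g\ge c+\delta)\le\frac12\mathbb P(g\ge c)$. Iterate this inequality, and apply the same argument to $-g$. ∎

A *Gaussian model* is a stationary random Hamiltonian $H(p,x,\xi)$, defined for all $\xi\in\mathbb R^{\mathbb Z^d}$, where the $\xi_y$ are i.i.d. standard Gaussians and:

- for some fixed $n$, the function $H(\cdot,x,\xi)$ depends only on the $\xi_y$ with $|y-x|\le n$;
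- for each $K$ there is $A_K$ such that, for all $|p|\le K$ and all $x$,

$$|H(p,x,\xi)-H(p,x,\xi')|\le A_K\sup_y|\xi_y-\xi'_y|.$$

**Proposition 5.2.** *For every Gaussian model and every $p$, there are $c,C>0$ such that*

$$\mathbb P\big(|F_L(0,p)-m_L(p)|>t\big)\le Ce^{-ct\sqrt{\log L}}\qquad(L\ge2,\ t>0).$$

*Consequently, every Gaussian model homogenizes.*

*Proof.* Let $f(\xi)$ be the value of $F_L(0,p)$ after setting $\xi_y=0$ for $|y|>L^2+n$. This does not change $H$ for $x\in B(0,L^2)$. Lemma 2.1 with $N=L$ gives $|f-F_L(0,p)|\le C/L$.

The function $f$ depends on finitely many coordinates. By (2.5), it is $A$-Lipschitz for the supremum norm, with $A$ independent of $L$. Hence $\sum_y|\partial_yf|\le A$ almost everywhere.

Let $Q=\{1,\dots,\lceil\sqrt L\rceil\}^d$, and average over translations:

$$g(\xi)=\frac1{|Q|}\sum_{x\in Q}f(\tau_x\xi).$$

By stationarity and (2.4), $|g-F_L(0,p)|\le CL^{-1/2}$. Also $\sum_y|\partial_yg|\le A$ almost everywhere, and

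$$\mathbb E|\partial_yg|\le\frac1{|Q|}\sum_{x\in Q}\mathbb E|\partial_{y-x}f|\le\frac A{|Q|}\le AL^{-1/2}.$$

Apply Lemma 5.1 with $\rho=L^{-1/2}$. Integrating its tail bound shows that the median of $g$ is within $C/\sqrt{\log L}$ of $\mathbb Eg$, and hence of $m_L(p)$. The stated estimate follows.

This estimate implies (1.5). A Gaussian model has finite range of dependence, so Theorem 3 applies. ∎

## 6. Proof of Theorem 1

We approximate $H$ uniformly by Gaussian models. Connectedness of $E$ is used only in the following lemma.

**Lemma 6.1.** *For every $\rho>0$ there are points $e_1,\dots,e_k\in E$, Lipschitz functions $w_1,\dots,w_k:\mathbb R\to[0,1]$ with sum $1$, and a coupling of $\omega_0\sim\nu$ with a standard Gaussian $\xi_0$, such that almost surely*

$$w_j(\xi_0)>0\quad\Longrightarrow\quad\operatorname{dist}(\omega_0,e_j)\le\rho.$$

*Proof.* Cover $E$ by finitely many open balls of radius $\rho/3$. Their intersection graph is connected because $E$ is. We can therefore list all the balls, with repetitions, as $U_1,\dots,U_k$ so that $U_j\cap U_{j+1}\ne\varnothing$. Let $e_j$ be the center of $U_j$.

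Given $\omega_0$, choose $J$ uniformly from $\{j:\omega_0\in U_j\}$. Since $\nu$ has full support, $\mathbb P(J=j)>0$ for every $j$. Partition $\mathbb R$ into consecutive intervals $I_1,\dots,I_k$ whose Gaussian measures are these probabilities. Given $(\omega_0,J)$, sample $\xi_0$ from the Gaussian law conditioned on $I_J$. Then $\xi_0$ is standard Gaussian.

Mollify the indicators of the $I_j$ at a common small scale. This gives a Lipschitz partition of unity $(w_j)$ in which $w_j$ vanishes outside $I_j$ and its neighboring intervals. If $w_j(\xi_0)>0$, then $|j-J|\le1$, and so

$$\operatorname{dist}(\omega_0,e_j)\le\operatorname{dist}(\omega_0,e_J)+\operatorname{dist}(e_J,e_j)\le\rho.\qquad∎$$

Fix $K$ and $\eta>0$. The function $H$ is uniformly continuous on the compact set $\overline B_K\times[-1,1]^d\times\Omega$. So there are a finite set $Q\subset\mathbb Z^d$ and $\rho>0$ such that, on this compact set,

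$$\max_{y\in Q}\operatorname{dist}(\omega_y,\omega'_y)\le\rho\quad\Longrightarrow\quad|H(p,x,\omega)-H(p,x,\omega')|\le\eta. \tag{6.1}$$

Take independent copies $(\omega_y,\xi_y)$, $y\in\mathbb Z^d$, of the coupling in Lemma 6.1. For $\mathbf j\in\{1,\dots,k\}^Q$, let $e^{\mathbf j}\in\Omega$ have coordinate $e_{j_y}$ at $y\in Q$ and $e_1$ elsewhere. Choose a smooth $\zeta\ge0$ supported in $(-1,1)^d$ with $\sum_{z\in\mathbb Z^d}\zeta(x-z)=1$. Define

$$\widetilde H(p,x,\xi)=\sum_{z\in\mathbb Z^d}\zeta(x-z)\sum_{\mathbf j}\Big(\prod_{y\in Q}w_{j_y}(\xi_{z+y})\Big)H(p,x-z,e^{\mathbf j}).$$

At each point this is a convex combination of boundedly many translates of members of the original admissible family. The weights do not depend on $p$ and are uniformly Lipschitz in $x$ and $\xi$. Thus (A1)–(A3) hold with new constants, and $\widetilde H$ is a Gaussian model.

Whenever a weight is positive, Lemma 6.1 and (6.1) show that $H(p,x-z,e^{\mathbf j})$ is within $\eta$ of $H(p,x-z,\tau_z\omega)=H(p,x,\omega)$ for $|p|\le K$. Hence $|\widetilde H-H|\le\eta$ on $B_K\times\mathbb R^d$ almost surely.

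Proposition 5.2 and Lemma 2.3 complete the proof. ∎

## 7. Proof of Theorem 2

Throughout this section $\sigma=0$. A first-order inequality $H(Du,x)\le\mu$ depends only on the $\mu$-sublevel set of $H$. We use this to build an auxiliary Hamiltonian one level at a time, with a different medium at each level.

**Proposition 7.1.** *Let $\Omega$ be as in Theorem 1, with a metric inducing its topology. Let $(H_\theta)_{\theta\in\mathbb R}$ be stationary random Hamiltonians on $\Omega$, taking values in one admissible family and nondecreasing in $\theta$. Suppose that for all $K,\eta>0$ there is $\rho>0$ such that*

$$H_{\theta-\eta}(p,x,\omega')\le H_\theta(p,x,\omega)+\eta \tag{7.1}$$

*whenever $\theta\in\mathbb R$, $|p|,|x|\le K$ and $\operatorname{dist}(\omega,\omega')\le\rho$. Then $H_\theta$ homogenizes for all but countably many $\theta$.*

*Proof.* *Step 1: the auxiliary Hamiltonians.* For $s\in\mathbb R$, define

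$$G_s(p,x,\omega)=\inf\{\mu\in\mathbb R:\ H_{s-\mu}(p,x,\omega)\le\mu\}.$$

The set in braces is a half-line. Hence, pointwise,

$$G_s<\mu\ \Longrightarrow\ H_{s-\mu}\le\mu,\qquad G_s>\mu\ \Longrightarrow\ H_{s-\mu}>\mu. \tag{7.2}$$

The definition also gives, for $\eta>0$,

$$\inf_\theta H_\theta\le G_s\le\sup_\theta H_\theta,\qquad G_s\le G_{s+\eta}\le G_s+\eta. \tag{7.3}$$

Let $X,X'$ be two values of $(p,x,\omega)$ such that $H_{\theta-\eta}(X')\le H_\theta(X)+\eta$ for all $\theta$. Then $G_s(X')\le G_s(X)+\eta$, as one sees by replacing $\mu$ with $\mu+\eta$ in the definition.

It follows that $G_s$ inherits the common moduli of continuity and Lipschitz bounds of the $H_\theta$ in $(p,x)$. By (7.1) it is also continuous in $\omega$, locally uniformly in $(p,x)$. It is stationary, and it is admissible by (7.3). Theorem 1 shows that $G_s$ homogenizes. Call its effective Hamiltonian $\overline G_s$.

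*Step 2: return to $H_\theta$ at a single level.* Fix $p$, and write $F_L^\theta$ for the function $F_L$ associated with $H_\theta$. We claim that, for each $s,\mu$ and $K$, almost surely,

$$\mu>\overline G_s(p)\quad\Longrightarrow\quad\limsup_{L\to\infty}\sup_{|x|\le KL}F_L^{s-\mu}(x,p)\le\mu, \tag{7.4}$$

$$\mu<\overline G_s(p)\quad\Longrightarrow\quad\liminf_{L\to\infty}\inf_{|x|\le KL}F_L^{s-\mu}(x,p)\ge\mu. \tag{7.5}$$

For (7.4), put $\lambda=\overline G_s(p)$, and fix $0<\eta<\mu-\lambda$ and $N\ge1$. Let $v$ solve (1.3) for $G_s$. Almost surely, for large $L$, we have $|v/L+\lambda|\le\eta$ on $B(0,(K+N)L)$.

In this ball, (7.2) gives $H_{s-\mu}(p+Dv,x)\le\mu$ in the viscosity sense. Thus $v+L(\lambda-\mu-\eta)$ is a subsolution there of (1.3) for $H_{s-\mu}$. Lemma 2.1 yields

$$F_L^{s-\mu}(x,p)\le\mu+2\eta+C/N\qquad\text{for }|x|\le KL.$$

Letting $\eta\to0$ and $N\to\infty$ proves (7.4). The proof of (7.5) is symmetric.

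*Step 3: the exceptional parameters.* By (7.3), the function $T(s)=s-\overline G_s(p)$ is continuous and nondecreasing, and $T(s)-s$ is bounded. So $T$ maps onto $\mathbb R$. For all but countably many $\theta$, the set $T^{-1}(\theta)$ is a single point $s_0$.

Fix such a $\theta$. For $s>s_0$, apply (7.4) with $\mu=s-\theta$. For $s<s_0$, apply (7.5) with $\mu=s-\theta$. Letting $s\to s_0$ along sequences from both sides gives, almost surely,

$$F_L^\theta(Lx,p)\to s_0-\theta\qquad\text{locally uniformly in }x.$$

Take the union of the exceptional sets over $p\in\mathbb Q^d$, and use (2.4) for the remaining slopes. ∎

**Proof of Theorem 2(b).** Take $E=[0,1]$ with Lebesgue measure, and set

$$H_\theta(p,x,\omega)=H\big(p,x,(\mathbf 1_{\{\omega_z\le\theta\}})_{z\in\mathbb Z^d}\big).$$

Given $K$ and $\eta$, there is a finite set $Q$ such that changing coordinates outside $Q$ changes $H$ by at most $\eta$ for $|p|,|x|\le K$. If $|\omega_z-\omega'_z|\le\eta$ on $Q$, then

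$$\mathbf 1_{\{\omega'_z\le\theta-\eta\}}\le\mathbf 1_{\{\omega_z\le\theta\}}\qquad\text{for }z\in Q.$$

Monotonicity of $H$ gives (7.1), so Proposition 7.1 applies. ∎

**Proof of Theorem 2(a).** Let $\theta_0$ be the intensity of $\Pi$, and fix $\Theta>\theta_0$.

Let $E$ be the space of compact subsets of $[0,1]^d\times[0,\Theta]$ that contain the top face $[0,1]^d\times\{\Theta\}$, with the Hausdorff metric. This space is compact. It is connected, because every element can be pushed continuously onto the top face.

Let $\nu$ be the law of the union of the top face with a unit-intensity Poisson process in $[0,1]^d\times[0,\Theta]$. Unions of the top face with a finite set are dense in $E$, and every neighborhood of such a union has positive probability. Thus $\nu$ has full support.

For $\omega\in E^{\mathbb Z^d}$ and $\theta\in\mathbb R$, put

$$\Pi_\theta(\omega)=\{z+y:\ z\in\mathbb Z^d,\ (y,t)\in\omega_z\text{ for some }t\le\theta\},$$

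$$V_\theta(x,\omega)=\sup_{y\in\Pi_\theta(\omega)}\varphi(x-y),$$

with $\sup\varnothing=0$. For $0<\theta<\Theta$, the set $\Pi_\theta$ is a Poisson process of intensity $\theta$. The functions $V_\theta$ are nondecreasing in $\theta$ and share the bound and the modulus of continuity of $\varphi$.

If $\omega_z$ and $\omega'_z$ are within Hausdorff distance $\rho$, then each point that $\omega'_z$ contributes to $\Pi_{\theta-\rho}(\omega')$ is within $\rho$ of $\Pi_\theta(\omega)$. Since $\varphi$ is uniformly continuous and vanishes at infinity, it follows that

$$V_{\theta-\eta}(x,\omega')\le V_\theta(x,\omega)+\eta\qquad(\theta\in\mathbb R,\ |x|\le K)$$

whenever $\omega$ and $\omega'$ are sufficiently close, depending on $K$ and $\eta$. The same holds with $\omega$ and $\omega'$ exchanged.

Set $H_\theta=H_0(p,V_\theta)$ if $H_0$ is nondecreasing in $v$, and $H_\theta=H_0(p,V_{-\theta})$ if it is nonincreasing. In both cases (7.1) holds, by uniform continuity of $H_0$ on compact sets. Proposition 7.1 gives homogenization for all but countably many intensities in $(0,\Theta)$.

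We remove the exceptions by scaling. Choose $c\to1$ along a sequence for which $\theta_0c^{-d}\in(0,\Theta)$ is not exceptional. The process $c\Pi$ has this intensity. Hence $H_0(p,V^{(c)}(x))$ homogenizes, where

$$V^{(c)}(x)=\sup_{y\in\Pi}\varphi(x-cy).$$

Since $\sigma=0$, homogenization is preserved when $H(p,x)$ is replaced by $H(p,cx)$. Indeed, $c^{-1}v_L(cx,p)$ solves the new equation (1.3) at scale $L/c$. So $H_0(p,V^{(c)}(cx))$ also homogenizes. Finally,

$$\sup_x|V^{(c)}(cx)-V(x)|\le\sup_x|\varphi(cx)-\varphi(x)|\longrightarrow0\qquad\text{as }c\to1.$$

By Lemma 2.3, $H_0(p,V(x))$ homogenizes. ∎
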